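\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title[Continual measurement of CAR]{Continual Measurements on CAR and a
Phase Transition in the a Posteriori Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The a posteriori dynamics of a quasi-free lattice Fermi field with random
local kicks is studied under a complete continual observation of its
occupation numbers. It is proved that in every dimension $d\ge2$, for a large
but fixed number of field components, the maximally mixed state does not
collapse exponentially: its mean entropy per site at time $T$ is at least
$T^{-1-o(1)}$ in the infinite volume limit. For the same system under
sufficiently frequent counting observations the collapse is exponential. This
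establishes a measurement-induced phase transition for free fermions with
short range dynamics and Born probabilities.
\end{abstract}

\maketitle

\section{Introduction}

A complete continual observation tends to turn a mixed quantum state into a
pure one. Belavkin \cite{Bel} derived the a posteriori equation for
measurements distributed in space-time and solved it for quasi-free Bose
systems. In a stationary example he found an exponential collapse to a pure
Gaussian state. For finite-dimensional systems the collapse takes place
whenever there are no dark subspaces \cite{MK}, and it is then exponential
\cite{BFPP,BAGG}. For an extended system one wants to know whether the
exponential law survives the infinite volume limit. A change of the answer
with the strength of observation is called a measurement-induced purification
transition \cite{GH}.

The basic quasi-free case is a lattice field satisfying the canonical
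anticommutation relations (CAR), with observed occupation numbers. Its
posterior states are Gaussian. Unlike the Kalman covariance of \cite{Bel},
however, their covariance depends on the record. Such a system loses entropy
at a rate that is quadratic in its mixedness \cite{FHH}, which suggests $1/T$
as the slowest decay of the entropy density. Loop models \cite{NS}, replica
sigma models \cite{Fava,Jian} and simulations relate the problem to electrical
conduction in space-time. In dimensions $d\ge2$ they predict a transition from
a conducting to an insulating phase \cite{PGM,CB}, and the decay $1/T$ is Ohm's
law for a slab of thickness $T$. To our knowledge the conducting phase has not
been established rigorously.

In this paper we prove its existence for all $d\ge2$ in a nearest neighbour
model with $N$ Majorana operators per site. The number $N$ is large, but it
does not depend on the volume or on the time. The analogous question for
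disordered Hamiltonians is that of extended states; see \cite{DSZ,DYYY} and the
recent preprint \cite{OAI}. Those results do not cover the present problem,
where the randomness is the measurement record and has the Born distribution.

We first represent the whole evolution as a family of commuting measurements
on one Gaussian state in $d+1$ dimensions, reversing the correspondence used
in \cite{Napp,BBA}. These measurements may be performed in any order. The
squared covariances form an electrical network, and a measurement acts on it
as a noisy star--mesh transformation. We control the noise by using a random
order and a matrix martingale, an idea taken from the Laplacian solver of Kyng
and Sachdeva \cite{KS}. Rare regions where this control fails are treated by
an induction on scales in the manner of \cite{FS}. The locality estimates are
modelled on \cite{Sim,ASFH}. Two further facts close the induction. Thinning
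the network makes the conductances at each node more evenly spread, and a
defective region can be measured harmlessly once they are spread well enough.

\section{A quasi-free lattice model with continual measurements}

Let $N=2(2d+1)n$. At every site of the torus $(\Z/L\Z)^d$, $L\ge3$, place $N$
Majorana operators $c_a=c_a^*$, with $c_ac_b+c_bc_a=2\delta_{ab}$. They are
grouped into $N/2$ modes with parities $\Pi_k=ic_{2k-1}c_{2k}$. The modes at a
site are divided into $2d+1$ groups of $n$, labelled by
$e\in\{0,\pm e_1,\dots,\pm e_d\}$.

At each integer time the Majorana operators at every site are rotated by an
independent Haar distributed matrix in $O(N)$, which is known to the observer.
Each group $e$ is then shifted by the vector $e$. Between these kicks all modes
are observed at a rate $\gamma$, in one of two ways. The \emph{diffusive}
observation is given by the linear wave equation of \cite{Bel},
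\[
dF+\tfrac12\sum_kL_k^2F\,dt=\sum_kL_kF\,dY_k,\qquad L_k=\sqrt\gamma\,\Pi_k .
\]
In the \emph{counting} observation each $\Pi_k$ is measured projectively at the
times of an independent Poisson process of rate $\gamma$. In both cases a unit
of time applies to each mode the instrument
\begin{equation}\label{instr}
\rho\mapsto(1+\mu\Pi)^{1/2}\rho\,(1+\mu\Pi)^{1/2}\,\nu(d\mu),
\end{equation}
where $\nu$ is a symmetric probability measure on $[-1,1]$. In the first case
$\mu=\tanh(2\sqrt\gamma\,Y(1))$. In the second case
$\nu=e^{-\gamma}\delta_0+\frac12(1-e^{-\gamma})(\delta_1+\delta_{-1})$. For
bounded $\gamma$ the integral $\int(1-\mu^2)\,d\nu$ is bounded away from zero.

Let $\rho_T$ be the posterior state at the integer time $T$, with $\rho_0$
maximally mixed. Its mean entropy per site is
\[
s_L(T)=-L^{-d}\,\E\tr\rho_T\ln\rho_T .
\]
The expectation is over the kicks and over the record with its physical (Born)
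distribution.

\begin{theorem}\label{main}
Let $d\ge2$.

\textup{(i)} For every $\gamma_0$ there is $N_0(d,\gamma_0)$ such that the
following holds for $N\ge N_0$, for $\gamma\le\gamma_0$ and for either
observation. For every $\epsilon>0$ there is $T_0$ with
\[
s_L(T)\ge T^{-1-\epsilon}\qquad\text{for all }T\ge T_0\text{ and }L\ge T^{11}.
\]

\textup{(ii)} For the counting observation,
$s_L(T)\le N(Ne^{-\gamma})^T$ for all $N,L,T$.
\end{theorem}

Thus for a fixed $N\ge N_0$ the counting model has two phases in infinite
volume. The collapse is exponential for $\gamma>\ln N$, and it is at most
algebraic for $\gamma\le\gamma_0$.

We begin with the space-time representation. Put $D=d+1$. At each space-time
point $v=(\mathbf x,t)$ place $N$ \emph{nodes}. A node is a pair of Majorana
indices, one incoming and one outgoing. To \emph{measure} the node $\{1,2\}$
means to measure $ic_1c_2$ projectively.

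Define a random pure Gaussian state by its covariance
$(M_0)_{ab}=\langle ic_ac_b\rangle$, $a\ne b$, as follows. Each mode of the
group $e$ joins two outgoing indices at $(\mathbf x,t)$ to two incoming indices
at $(\mathbf x+e,t+1)$ by the block
\begin{equation}\label{choi}
\begin{pmatrix}-\mu\mathsf J&\sqrt{1-\mu^2}\,I\\
-\sqrt{1-\mu^2}\,I&\mu\mathsf J\end{pmatrix},\qquad
\mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
The numbers $\mu$ are independent with law $\nu$. We call such a pair of points
a \emph{bond}. Then the incoming indices and the outgoing indices at every
point are rotated by independent Haar matrices in $O(N)$. The resulting matrix
$M_0$ is antisymmetric and orthogonal.

For any covariance $M$ and sets of indices $A,B$ we write
\[
w(A,B)=\sum_{a\in A,\,b\in B}M_{ab}^2
\]
and call this the \emph{weight} between $A$ and $B$.

\begin{lemma}\label{static}
Measure all nodes with $0<t<T$. Up to on-site rotations, the state of the
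incoming indices at time $T$ has the law of $\rho_T$. Moreover
\[
L^ds_L(T)\ge\tfrac12\ln2\;\E\,w(\{t\le0\},\{t\ge T\}).
\]
\end{lemma}

\textbf{Proof.} The block \eqref{choi} results from applying \eqref{instr} to
one half of a maximally entangled state. That half is maximally mixed, so $\mu$
has law $\nu$. Hence the layer of $M_0$ between $t$ and $t+1$ can be prepared
from pairs with $ic_ac_b=1$, by applying to the operators $c_b$ a rotation, the
shift, the observation and another rotation.

These operations commute with the measurement of the nodes at time $t$, so we
may measure those nodes first. This is teleportation. By \eqref{one} below,
measuring $ic_{a'}c_a$ gives a fair sign $\sigma$ and transfers the state of
$c_{a'}$ to $\sigma c_b$. Proceeding in the order of time, we obtain the given
dynamics with kicks $O\operatorname{diag}(\sigma)O'$. These are Haar
distributed and independent of the past. The outgoing indices at time $0$
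purify $\rho_0$, and the layers outside $[0,T]$ are decoupled.

If the covariance of $\rho_T$ has eigenvalues $\pm i\alpha_k$, the weight in
question is $2\sum(1-\alpha_k^2)$. The entropy is the sum of the binary
entropies of $(1+\alpha_k)/2$, and each is at least $(1-\alpha_k^2)\ln2$.
\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{main}(ii).} Call a bond open if one of its modes
has $\mu=0$. Bonds are open independently, with probability at most
$ne^{-\gamma}$. The matrix $M_0$ is a direct sum over the open clusters, and
measuring nodes preserves this decomposition. The entropy is at most the rank
of the block joining times $0$ and $T$. This rank is at most $N$ times the
number of points at time $0$ that start an open self-avoiding path of $T$
bonds. Each point meets $2(2d+1)$ bonds, so it starts such a path with
probability at most $(Ne^{-\gamma})^T$. \hfill$\Box$

\medskip
The rest of the paper proves (i). We work on $\Z^D$, $D\ge3$, with the maximum
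distance, and $Q(v,r)$ is the cube of radius $r$ about $v$. Nodes and indices
inherit the position of their point. Only nodes in a finite set
$\Lambda\subset\Z^D$ will be measured. We denote by $\Omega$ the set of indices
within distance $1$ of $\Lambda$; the other rows of $M_0$ never change.
Constants $C,c>0$ depend only on $d$ and $\gamma_0$.

\section{A posteriori covariances as electrical networks}

Let $M$ be a real antisymmetric orthogonal matrix. We recall the consequences
of Wick's formula for measuring a set $W$ of nodes \cite{Bra}. With
$\mathsf J_\sigma=\bigoplus_{y\in W}\sigma_y\mathsf J$, the outcome $\sigma$
has probability $2^{-|W|}|\Pf(M_{WW}+\mathsf J_\sigma)|$. The remaining indices
are left in the pure Gaussian state
\begin{equation}\label{schur}
M'=M-M_{\cdot W}(M_{WW}+\mathsf J_\sigma)^{-1}M_{W\cdot}.
\end{equation}
We set the rows and columns of measured nodes equal to zero.

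For a single node $y=\{1,2\}$ put $m=m_y=M_{12}$, and $p_a=M_{1a}$,
$q_a=M_{2a}$ for $a\notin y$. Then $|p|^2=|q|^2=1-m^2$ and $p\perp q$. The
outcome $\sigma$ has probability $(1+\sigma m)/2$, and
\begin{equation}\label{one}
M'_{ab}=M_{ab}+\xi(p_aq_b-q_ap_b),\quad \xi=\frac{-1}{m+\sigma},\quad
\E\xi=0,\quad\E\xi^2=\frac1{1-m^2}.
\end{equation}
If $|m|=1$, nothing else changes.

The measurements commute, so the posterior state does not depend on their
order. The next node may be chosen using the previous outcomes and independent
randomness. Every such procedure has the following properties.

\begin{itemize}
\item[(M1)] If $a,b$ are not measured, $M_{ab}$ is a martingale.
\item[(M2)] If $A,B$ are disjoint and each measured node lies in $A$ or in $B$,
then $w(A,B)$ is a supermartingale.
\item[(M3)] If all measured nodes lie in $B$ and $a\notin B$, then
$\E\sum_b(M'_{ab}-M_{ab})^2\le5w(a,B)$.
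\item[(M4)] For a fixed set $W$, we have
$\E|(M_{WW}+\mathsf J_\sigma)^{-1}_{ab}|\le1$.
\end{itemize}

Indeed, (M1) is \eqref{one}. If a node in $B$ is measured, each row $a\in A$
keeps norm one, while its squared entries outside $B$ increase in the mean.
This gives (M2). In (M3) the columns outside $B$ contribute at most $w(a,B)$
for the same reason, and those in $B$ contribute at most $4w(a,B)$.

For (M4), the probability of $\sigma$ times the absolute value of the entry is
$2^{-|W|}$ times the absolute value of the Pfaffian with $a,b$ deleted. Suppose
that $a,b$ belong to different nodes and have partners $a',b'$. By Wick's
formula this product equals $\frac14|\langle c_{a'}c_{b'}P\rangle|$, where $P$
projects onto the outcomes of the other nodes. It is at most
$\frac14\langle P\rangle$, which sums to one over $\sigma$. If $a,b$ form a
node, the product equals $\frac12\langle P\rangle$, which also sums to one.

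For a finitely supported real function $u$, constant on each node, put
\[
\Gamma(u)=\tfrac12\sum_{a,b}M_{ab}^2(u_a-u_b)^2
=\tfrac12\|[M,u]\|_{\rm HS}^2 .
\]
This is the energy of a network with conductances $w_{xz}=w(x,z)$ between
distinct nodes; we set $w_{xx}=0$. The total conductance at a node $x$ is
$w_x=2(1-m_x^2)$. The energy of the star of $y$ is
\[
\Gamma^y(u)=\min_{\bar u\in\mathbb R}\sum_a(p_a^2+q_a^2)(u_a-\bar u)^2,
\qquad\text{so that}\quad\sum_y\Gamma^y\le2\Gamma .
\]

\begin{lemma}\label{star}
Measure a node $y$ with $|m_y|\le\frac12$, and let
$X(u)=\Gamma'(u)-\min_{u_y}\Gamma(u)$. Then $\E X(u)\ge0$ and
$|X(u)|\le15\,\Gamma^y(u)$.
\end{lemma}

\textbf{Proof.} Subtract the minimizing constant $\bar u$ from $u$. Then
$\alpha:=\sum p_a^2u_a=-\sum q_a^2u_a$. Put $\alpha'=\sum p_aq_au_a$ and
$\kappa=1-m^2$. Orthogonality of the rows of $M$ gives $Mq=-mp$ and $Mp=mq$ off
$y$. Substituting \eqref{one} and expanding the squares, we obtain
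\[
X=-\Gamma^y-\xi\bigl(2m\Gamma^y+4\langle up,M(uq)\rangle\bigr)
+\xi^2\bigl(\kappa\Gamma^y+2\alpha^2+2\alpha'^2\bigr).
\]
Hence $\E X=2(\alpha^2+\alpha'^2)/\kappa\ge0$. Since
$\Gamma^y=|up|^2+|uq|^2$, the first bracket is at most $3\Gamma^y$ in absolute
value. Bessel's inequality gives
$\alpha^2+\alpha'^2\le\kappa\min(|up|^2,|uq|^2)$, so the second bracket is at
most $2\Gamma^y$. Finally $|\xi|\le2$. \hfill$\Box$

\section{Measurements in a flat network}

Let $U$ be a finite set of unmeasured nodes. On functions supported in $U$ we
have $\Gamma=\mathsf D-\mathsf W$, where
$\mathsf D=\operatorname{diag}(w_x)$ and $\mathsf W=(w_{xz})$. Thus all indices
outside $U$ are grounded. When this matrix is positive definite, let $G$ be its
inverse and put $\mathsf P=\mathsf D^{-1/2}\mathsf W\mathsf D^{-1/2}$. Then
\begin{equation}\label{neumann}
\mathsf D^{1/2}G\,\mathsf D^{1/2}=\sum_{k\ge0}\mathsf P^k
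=1+\mathsf P+\mathsf P(1-\mathsf P)^{-1}\mathsf P .
\end{equation}
We call $U$ \emph{$\lambda$-flat} if $G$ exists and, for all $x\in U$ and all
$f\ge0$ on $U$,
\begin{equation}\label{flat}
|m_x|\le\tfrac12,\qquad\sum_{z\in U}w_{xz}^2\le\lambda,\qquad
\langle f,Gf\rangle\le(1+\lambda^{1/10})\sum_z\frac{f_z^2}{w_z}
+\lambda^2\|f\|_1^2 .
\end{equation}
The parameters $\lambda,\varepsilon,\tau$ in this section are sufficiently
small.

\begin{lemma}\label{basic}
\textup{(a)} If $U$ is $\lambda$-flat, then $w_xG_{xx}\le1+C\lambda$. For
$f\ge0$ and $u$ supported in $U$ we also have
\begin{equation}\label{lev}
\sum_xf_xu_x^2\le(\max f+\lambda^2\|f\|_1)\,\Gamma(u).
\end{equation}
\textup{(b)} If $|m_x|\le\frac12$ and $w_xG_{xx}\le1+C\varepsilon$ on $U$, then
$U$ is $\varepsilon^{1/5}$-flat.
\end{lemma}

\textbf{Proof.} (a) The first claim follows by applying \eqref{flat} to the
last term of \eqref{neumann}. The best constant in \eqref{lev} is the largest
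eigenvalue of $f^{1/2}Gf^{1/2}$. This matrix has nonnegative entries, so the
eigenvalue has a unit eigenvector $g\ge0$. Apply \eqref{flat} to $f^{1/2}g$ and
use $w_x\ge\frac32$.

(b) The last term of \eqref{neumann} is at least $\mathsf P^2/2$ as a form, and
its diagonal entries are at most $C\varepsilon$. So all its entries are at most
$C\varepsilon$, and $\sum_zw_{xz}^2\le C\varepsilon$. Hence
$G_{xz}\le C\sqrt\varepsilon$ for $x\ne z$, which gives \eqref{flat}.
\hfill$\Box$

\medskip
The next lemma is the main estimate. It uses Freedman's inequality \cite{Fre}:
a martingale starting at zero, with increments bounded by $b$ and total
conditional variance at most $V$, reaches the level $t$ with probability at
most $\exp(-t^2/(2V+2bt))$. It also uses the inequality
$\tr(B^{1/2}AB^{1/2})^k\le\tr A^kB^k$ for positive matrices and $k\ge1$
\cite{Ara}. Put $\theta=26/25$.

\begin{lemma}[Thinning]\label{thin}
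Let $U$ be $\lambda$-flat, with $|m_x|\le\frac12-\lambda^{1/5}$ on $U$ and
$\ln|U|\le\lambda^{-1/1000}$. Fix $U'\subset U$ and measure $U\setminus U'$.
With probability at least $1-\exp(-\lambda^{-1/100})$ the following hold for
all $u$ supported in $U'$ and all $x\in U'$:
\begin{gather}
\Gamma'(u)\ge(1-\lambda^{1/5})\min\{\Gamma(\tilde u):
\operatorname{supp}\tilde u\subset U,\ \tilde u|_{U'}=u\},\label{t1}\\
|m'_x-m_x|\le\lambda^{1/5},\qquad
\sum_{z\in U'}(w'_{xz})^2\le\sum_{z\in U'}w_{xz}^2+\tfrac12\lambda^\theta.
\label{t2}
\end{gather}
\end{lemma}

\textbf{Proof.} Measure the nodes in a uniformly random order. At a given step
let $l$ be the number of nodes still to be measured, and let $y$ be the next
one. The sum of $1/l$ over all steps is at most $H=2\lambda^{-1/1000}$.

On functions supported in the original set $U$, let $\Gamma_0$ be the initial
form. Let $\widehat\Gamma$ be $\Gamma_0$ plus the sum of the forms $X$ of
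Lemma \ref{star} produced so far. Each step removes from $\Gamma$ a square
$w_y(u_y-\bar u)^2$, in which $\bar u$ depends only on the remaining nodes.
Therefore $\widehat\Gamma$ is the current $\Gamma$ plus these squares, and its
minimum over the measured variables is the current $\Gamma$.

Stop when one of the following three conditions fails:
\[
\widehat\Gamma\ge(1-\lambda^{1/5})\Gamma_0,\qquad
|m_x-m_x(0)|\le\lambda^{1/5},\qquad\sum_zw_{xz}^2\le2\lambda .
\]
Here $x,z$ range over the remaining nodes of $U$. We estimate the steps up to
and including the one at which we stop.

\emph{The energy.} By \eqref{lev} for $\Gamma_0$,
\[
\Gamma^y(u)\le\sum_zw_{yz}u_z^2\le C\sqrt\lambda\,\widehat\Gamma(u).
\]
Choose coordinates in which $\Gamma_0=1$. Put
$Y=\widehat\Gamma^{-1/2}X\widehat\Gamma^{-1/2}$ and
$A_y=\widehat\Gamma^{-1/2}\Gamma^y\widehat\Gamma^{-1/2}$. By Lemma \ref{star},
$Y=15A_y^{1/2}SA_y^{1/2}$ with $\|S\|\le1$, so
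$Y^2\le C\sqrt\lambda\,A_y$. Since $\sum_yA_y\le2$, averaging over $y$ and its
outcome gives
\[
\E Y\ge0,\qquad\E Y^2\le C\sqrt\lambda/l .
\]
For $k=\lambda^{-1/4}$ we have $(1+Y)^{-k}\le1-kY+Ck^2Y^2$. Hence
\[
\E\tr(\widehat\Gamma+X)^{-k}\le\E\tr\widehat\Gamma^{-k}(1+Y)^{-k}
\le(1+C/l)\tr\widehat\Gamma^{-k}.
\]
If the first condition fails, the trace exceeds $\exp(\lambda^{-1/20})$. This
has probability at most $|U|\exp(CH-\lambda^{-1/20})$.

\emph{The numbers $m_x$.} By \eqref{one}, $m_x$ is a martingale with increments
at most $w_{xy}\le\sqrt{2\lambda}$ and total conditional variance at most
$2H\lambda$. By Freedman's inequality it moves by $\lambda^{1/5}$ with
probability at most $2\exp(-c\lambda^{-3/10})$.

\emph{The sums of squares.} Fix $x$ and put $f_z=w_{xz}$. By the first
condition, the current $G$ is at most $(1-\lambda^{1/5})^{-1}$ times the
restriction of the initial one. All terms in \eqref{neumann} have nonnegative
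entries, so for the current network
\begin{equation}\label{triangle}
\langle f,\mathsf Wf\rangle\le
\langle\mathsf Df,G\mathsf Df\rangle-\langle f,\mathsf Df\rangle
\le C\lambda^{1/10}\|f\|_2^2+C\lambda^2\le C\lambda^{11/10}.
\end{equation}
Measuring $y\ne x$ adds to the $2\times2$ block $M_{xz}$ a matrix $\xi K_z$
with $\|K_z\|_{\rm HS}^2\le f_yw_{yz}$. Consider $\sum f_z^2$, taken either over
all remaining nodes of $U$ or over $U'$. Expanding
$\|M_{xz}+\xi K_z\|_{\rm HS}^4$ shows that its increment is at most
$\xi d_y+Ce_y$, where
\[
d_y=4\sum_{z\ne y}f_z\langle M_{xz},K_z\rangle,\qquad
e_y=f_y(\mathsf Wf)_y+\lambda f_y^2 .
\]
The Cauchy--Schwarz inequality gives $d_y^2\le C\lambda e_y$ and
$e_y\le C\lambda^{3/2}$. By \eqref{triangle},
$\sum_ye_y\le C\lambda^{11/10}$.

Thus the variables $\xi d_y+Ce_y$ are bounded by $C\lambda^{5/4}$. Their
conditional means add up to at most $CH\lambda^{11/10}$, and their conditional
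variances to at most $CH\lambda^{21/10}$. Their partial sums therefore reach
$\frac12\lambda^\theta$ with probability at most $\exp(-c\lambda^{-1/50}/H)$.
This controls both the third condition and the last inequality in \eqref{t2}.
A union bound over $x$ completes the proof. \hfill$\Box$

\medskip
We must also measure nodes about which nothing is known. Such a measurement can
strongly affect a few nodes of $U$, even if they are weakly coupled to it. We
remove those nodes first.

\begin{lemma}[Removal of a defect]\label{heal}
Let $10\ln(1/\tau)\le h\le1/\tau$. Let $U$ be $\lambda$-flat with
$\lambda\le\tau^{50}$, and let $|m_x|\le\frac12-\tau^{1/3}$ on $U$. Let $Z$ be
a set of nodes outside $U$, with $k\le1/\tau$ indices.

There is a procedure that measures at most $\tau^{-7}$ nodes of $U$ and then
all of $Z$. Each of these nodes of $U$ has weight at least $e^{-7h}$ to $Z$
when it is selected. With probability at least $1-e^{-3h/2}$, the remaining set
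$U'$ is $\tau^{1/2}$-flat, the numbers $m_x$ on $U'$ have changed by at most
$C\sqrt\tau$, and $\Gamma'\ge(1-C\sqrt\tau)\Gamma$ on functions supported in
$U'$.
\end{lemma}

\textbf{Proof.} Let $V$ be the current block of $M$ with columns in $Z$ and
rows outside $Z$. For $\zeta\in\mathbb R^k$ put
\[
\|\zeta\|_*=\max\Bigl(\max_{a\in U}|(V\zeta)_a|,\ e^{-6h}|\zeta|\Bigr),\qquad
\Phi(\zeta)=|V\zeta|^2+e^{-6h}|\zeta|^2,
\]
where $a\in U$ means that $a$ is an index of a node of $U$. We work in rounds
until $\|\zeta\|_*^2\le\tau\Phi(\zeta)$ for all $\zeta$. In a round we select
and then measure every node of $U$ that has an index $a$ with
\[
\sup_\zeta\,(V\zeta)_a^2/\Phi(\zeta)>\tau/(8k)^2 .
\]
Such a node has weight at least $e^{-7h}$ to $Z$. The sum of these suprema over
all $a$ is $\tr V(V^\top V+e^{-6h})^{-1}V^\top\le k$. So a round measures at
most $64\tau^{-4}$ nodes.

Consider the first $\tau^{-7}$ measurements. By induction on \eqref{one}, the
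entries of $M$ between distinct nodes of $U$ stay below $2\lambda^{1/4}$, and
$|m_x|$ stays below $\frac12$. Indeed each step changes them by at most
$16\lambda^{1/2}$. Each step also changes a remaining coordinate $(V\zeta)_a$,
$a\in U$, by at most $8\lambda^{1/4}\|\zeta\|_*$. A whole round changes it by
at most $\tau^8\|\zeta\|_*$.

Let $\mathcal K$ and $\mathcal K'$ be the unit balls of $\|\cdot\|_*$ before
and after a round. Before the round there is a $\zeta$ with
$\|\zeta\|_*^2=1>\tau\Phi(\zeta)$. After it, the selection rule gives
$\|\zeta\|_*\le1/(4k)$. So $\mathcal K'$ contains $\pm4k\zeta$, and it also
contains $\mathcal K/(1+\tau^8)$. Let $\pi$ be the orthogonal projection along
$\zeta$. The longest chord of $\mathcal K$ parallel to $\zeta$ is the central
one, and the Steiner symmetral of $\mathcal K'$ contains a double cone over
$\pi\mathcal K'$. Hence
\[
\operatorname{vol}\mathcal K\le2|\zeta|\operatorname{vol}\pi\mathcal K,\qquad
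\operatorname{vol}\mathcal K'\ge8|\zeta|\operatorname{vol}\pi\mathcal K'
\ge2\operatorname{vol}\mathcal K .
\]
The body $\mathcal K$ always lies between the Euclidean balls of radii $1$ and
$e^{6h}$. So there are at most $9kh$ rounds, and fewer than $\tau^{-7}$
measurements.

Now measure $Z$, and put $R=(M_{ZZ}+\mathsf J_\sigma)^{-1}$. By (M4),
$\|R\|\le e^{2h}$ except with probability $k^2e^{-2h}\le e^{-3h/2}$. By
\eqref{schur}, $\|VRV^\top\|\le2$. Thus $\Phi(RV^\top g)\le5$ for every unit
vector $g$. The stopping rule now shows that the rows $a\in U'$ of $VRV^\top$
and of $V$ have norm at most $3\sqrt\tau$.

Let $\Delta$ be the total change of $M$ in the procedure. Its rows in $U'$ have
norm at most $C\sqrt\tau$. Its rank is at most $C\tau^{-7}$ and its norm is at
most $2$, so $\|\Delta\|_{\rm HS}^2\le C\tau^{-7}$. Apply \eqref{lev} with $f$
given by the squared row norms. For $u$ supported in $U'$ this gives
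\[
\|[\Delta,u]\|_{\rm HS}^2\le4\|u\Delta\|_{\rm HS}^2\le C\tau\,\Gamma(u).
\]
The bound on $\Gamma'$ follows, and with it $G'\le(1+C\sqrt\tau)G$ on $U'$. We
also have $w'_{xz}\le C\tau$ on $U'$. Hence \eqref{flat} holds with parameter
$\tau^{1/2}$. \hfill$\Box$

\section{The range of a posteriori correlations}

We say that $M$ has \emph{range $r$ with error $\delta$} if
$\sum_{|a-b|\ge r}M_{ab}^2\le\delta$. Together with a Sobolev inequality, a
range bound localizes the large values of a function.

\begin{lemma}\label{level}
Let $M$ have range $r$ with error $\delta$, and let
$\|u\|_6^2\le A\,\Gamma(u)$ for all $u$ supported in $U$. If such a $u$ has
$\Gamma(u)=1$, then $(|u|-\tau)_+$ is a sum of functions $g_k$ with disjoint
supports of diameter at most $rA^3\tau^{-6}$, and
$\sum_k\Gamma(g_k)\le1+A\delta$.
\end{lemma}

\textbf{Proof.} The function $(|u|-\tau)_+$ has energy at most one, and its
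support has at most $A^3\tau^{-6}$ nodes. Split the support into components
connected by steps shorter than $r$. Since $u^2\le A$, the cross terms in the
energy add up to at most $A\delta$. \hfill$\Box$

\medskip
Next we show that a random set of unmeasured nodes absorbs correlations. Fix a
large integer $K=K(D)\ge20D+35$. To \emph{mark at scale $r$} means to mark every
node of $\Z^D$ independently with probability $q=r^{-20D-3}$. A node is
\emph{isolated} if it is marked and no other marked node lies within distance
$r^{20}$.

\begin{lemma}[Absorption]\label{absorb}
Let $r\ge N$ be a large integer, and let $M$ have range $r$ with error
$\delta$. Let $S$ be a set of unmeasured nodes in $\Lambda$, and let $E$ be a
set covered by at most $r$ cubes of radius $r^{20}$. Mark at scale $r$, and
measure all nodes of $S$ except the isolated ones outside $E$. Then
\[
\E\sum_{|a-b|\ge r^K}(M'_{ab})^2\le C|\Omega|^3(\delta+e^{-r}).
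\]
\end{lemma}

\textbf{Proof.} Write $v_1$ for the first coordinate. We bound the mean weight
between $A=\{v_1\le0\}$ and $\{v_1\ge r^K\}$; summing over the coordinates and
over at most $|\Omega|$ translates then gives the lemma. By (M2) we may omit
the measurements in these two half-spaces. For the resulting experiment put
\[
\phi(l)=\E\,w'(A,\{v_1\ge lr^{30}\}),\qquad1\le l\le r^{K-30}.
\]

Call a node $y\in S$ \emph{free} if $y\notin E$ and no other marked node lies
within distance $r^{20}$. Suppose that a chain of non-free nodes of $S$, with
steps at most $r$, has diameter at least $r^{30}/2$. Then there is a chain of
$r^8$ distinct marked nodes with steps at most $3r^{20}$, starting within
distance $r^{20}$ of $\Lambda$. Since $N(7r^{20})^Dq\le\frac12$, this has
probability at most $|\Omega|e^{-r}$.

Fix marks for which there is no such chain, and let $l<r^{K-30}$. Let $B$
consist of $\{v_1<lr^{30}\}$ and of the non-free nodes of $S$ joined to it by
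steps at most $r$ through non-free nodes of $S$. Let $\Sigma$ be the set of
indices outside $B$ within distance $r$ of $B$, and let $F$ be the rest. Then
$\Sigma$ lies in the layer $lr^{30}\le v_1<(l+1)r^{30}$, and all nodes of $S$
in $\Sigma$ are free.

Perform first the measurements in $B$. By (M2), at that moment
$\E\,w(A,F)\le\delta$. Again by (M2), the remaining measurements do not
increase $\E\,w(A,\Sigma\cup F)$. It remains to bound $\E\,w(A,\Sigma)$ at that
moment.

For a free node $y\in\Sigma$, (M1) bounds $\E\,w(A,y)$ by its final value in
the experiment in which $y$ is marked. Marking a free node leaves it unmeasured
and changes the status of no other node. Being free does not depend on the
node's own mark. Averaging over the marks, the contribution of $y$ is therefore
at most $q^{-1}\E\,w'(A,y)$. For indices outside $S$, (M1) gives the same bound
without the factor $q^{-1}$. Hence
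\[
\phi(l+1)\le\delta+|\Omega|^2e^{-r}+q^{-1}\bigl(\phi(l)-\phi(l+1)\bigr).
\]
It follows that $\phi(l)\le\delta+|\Omega|^2e^{-r}+(1+q)^{1-l}|\Omega|$. Take
$l=r^{K-30}$, for which $ql\ge r^2$. \hfill$\Box$

\section{An induction on the space-time scales}

Fix an integer $\beta$ with $\theta^{\beta-1}\ge K$, and put
\[
r_i=2^{K^i},\qquad h_i=\exp(i^{3/2}),\qquad\varepsilon_i=\exp(-i^2).
\]
Thus $r_{i+1}=r_i^K$. Let $j_0$ be the least index with $r_{j_0}\ge N$. The
\emph{levels} are the numbers $j=j_0,\beta j_0,\beta^2j_0,\dots$; they are all
large when $N$ is large. For a level $j$ we write $J=\beta j$ and $h=h_J$. In
the list
\begin{equation}\label{order}
\ln r_{J+3},\qquad h_j,\qquad h,\qquad1/\varepsilon_j,\qquad r_j
\end{equation}
each term eventually exceeds every fixed power of the preceding one. At level
$j$ we call a quantity \emph{negligible} if it is at most $\exp(-\sqrt{r_j})$.

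Mark independently at every scale $r_i$. We define by induction the
\emph{$j$-experiment} in a finite set $\Lambda$, its set $S_j^\Lambda$ of
unmeasured nodes in $\Lambda$, and the $j$-good points. The $j_0$-experiment
measures nothing.

A point $v$ is \emph{$j$-good} if the $j$-experiment in $Q(v,r_{j+3})$, with
unmeasured set $S$, has the following two properties. Otherwise $v$ is
\emph{$j$-bad}.
\begin{itemize}
\item[(G1)] Every $x\in S$ located at $v$ satisfies $|m_x|\le\frac12-\frac1j$,
and $w_xu_x^2\le(1+\varepsilon_j)\Gamma(u)$ for all $u$ supported in
$S\cap Q(v,r_{j+3}/2)$.
\item[(G2)] The set $S\cap Q(v,r_j)$ is not empty. Any two nodes of
$S\cap Q(v,9r_j)$ are joined by a path in $S\cap Q(v,r_{j+1})$ whose
conductances are at least $r_{j+1}^{-3D}$.
\end{itemize}

A \emph{defect} of $\Lambda$ is a $j$-bad point $v$ with
$Q(v,r_{j+3})\subset\Lambda$. The $J$-experiment in $\Lambda$ begins with the
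$j$-experiment. It then measures all of $S_j^\Lambda$ except the nodes that are
farther than $2r_{J-1}$ from every defect and are isolated at all scales $r_i$
with
\[
i\in I_j=\{j+4,j+5,\dots,J-3\}\cup\{J-1\}.
\]

By induction, the measured set increases with $\Lambda$. In particular the
$j$-experiment in $\Lambda$ reveals the defects, so the definition is
legitimate. If $\Lambda\subset\Lambda'$, the additional nodes measured by the
$j$-experiment in $\Lambda'$ lie within distance $3r_{j-1}$ of
$\Lambda'\setminus\Lambda$. Finally, $j$-experiments in sets at mutual distance
at least $r_j/3$ are independent. Indeed they use disjoint sets of marks and of
the variables defining $M_0$, and the Pfaffian giving the law of their outcomes
factorizes.

\begin{theorem}\label{scales}
If $N\ge N_0(d,\gamma_0)$, the following hold at every level $j$.
\begin{itemize}
\item[$(A_j)$] Each point is $j$-bad with probability at most $e^{-h_j}$.
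\item[$(B_j)$] After the $j$-experiment in any finite set, every index $a$
satisfies $\E\sum_{b:\,|a-b|\ge r_j}M_{ab}^2\le e^{-h_j}$.
\end{itemize}
\end{theorem}

We first derive two consequences of $(B_j)$.

\begin{lemma}\label{decay}
Assume $(B_j)$ and $\ln|\Omega|\le h_j/5$. After the $j$-experiment in
$\Lambda$,
\[
\E|M_{ab}|\le2^{-\lfloor|a-b|/(2r_j)\rfloor}.
\]
\end{lemma}

\textbf{Proof.} Consider $\E\sum|M_{ab}|$, with the sum over $a$ in
$\{v_k\le s\}$ and $b$ in $\{v_k\ge s+r\}$. Let $\psi(r)$ be its supremum over
the coordinate $k$, the number $s$, and the $j$-experiments in subsets of
$\Lambda$. By $(B_j)$, $\psi(r_j)\le|\Omega|^2e^{-h_j/2}\le\frac12$. It
suffices to prove, for $r,r'\ge r_j$, that
\[
\psi(r+r_j+r')\le\psi(r)\psi(r').
\]

Consider the wall $s+r\le v_k\le s+r+r_j$. Delete its middle third from the
given subset, and perform the $j$-experiments in the two remaining parts. All
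further measurements of the full experiment take place in the wall. By (M1) and
Jensen's inequality, we may replace them by the measurement of the set $W$ of
all remaining nodes of the subset in the wall.

Let $a$ and $b$ lie in the two outer half-spaces. Before $W$ is measured we
have $M_{ab}=0$. The entries of $M_{aW}$ and of $M_{Wb}$ are entries of the
covariances produced by the two separate experiments, which are independent.
Now apply \eqref{schur} and (M4). \hfill$\Box$

\medskip
Let $\Lambda$ be a box. Let $U$ be the set of nodes of $S_j^\Lambda$ that are
farther than $2r_{j+3}$ from the defects and from the complement of $\Lambda$.
For each $j$-good point $v$ of the grid $3r_j\Z^D$ with
$Q(v,r_{j+3})\subset\Lambda$, choose a node
$x(v)\in S_j^\Lambda\cap Q(v,r_j)$. For $u$ supported in $U$ put
$\hat u_v=u_{x(v)}$, and put $\hat u_v=0$ at the other grid points. Let $v(x)$
be a grid point nearest to $x$.

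\begin{lemma}\label{glue}
Assume $(B_j)$ and $\ln|\Omega|\le h_j/5$. With probability at least
$1-e^{-2h}$ the following hold after the $j$-experiment in $\Lambda$. The
matrix $M$ has range $r_{j+1}$ with error $e^{-r_j}$. The set $U$ is
$\varepsilon_j^{1/5}$-flat, with $|m_x|\le\frac12-\frac1j+\varepsilon_j$. For
all $u$ supported in $U$,
\begin{equation}\label{poinc}
\sum_{v\sim v'}(\hat u_v-\hat u_{v'})^2+\sum_{x\in U}(u_x-\hat u_{v(x)})^2
+\|u\|_6^2\le r_{j+2}\,\Gamma(u),
\end{equation}
where $v\sim v'$ are neighbours in the grid.
\end{lemma}

\textbf{Proof.} The range bound follows from Lemma \ref{decay} and Markov's
inequality. Next compare the experiment in a cube
$Q(v,r_{j+3})\subset\Lambda$ with the experiment in $\Lambda$. By
Lemma \ref{decay} and (M3), outside an event of the allowed probability, their
rows in $Q(v,r_{j+3}/2)$ differ by at most $e^{-r_j}$ for all such $v$.

Each nonzero difference in the first two sums of \eqref{poinc} is a difference
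of $u$ at two nodes in $Q(v,9r_j)$, for a good point $v$. Estimate it along the
path given by (G2). The lengths of these paths, their inverse conductances, and
the number of paths through a given pair of nodes are all at most
$r_{j+1}^C$. So the two sums are at most $r_{j+1}^C\Gamma(u)$. The Sobolev
inequality $\|\hat u\|_6^2\le C\sum_{v\sim v'}(\hat u_v-\hat u_{v'})^2$ holds
because $D\ge3$. It gives a bound of the same form for $\|u\|_6^2$. The
exponent $C$ depends only on $D$, so \eqref{poinc} follows when $K$ is large.

Let $\Gamma(u)=1$ and $x\in U$. Apply Lemma \ref{level} with
$\tau=\varepsilon_j$. The piece whose support contains $x$, if there is one,
has diameter less than $r_{j+3}/2$. So (G1) at the position of $x$ gives
$w_x(|u_x|-\varepsilon_j)_+^2\le1+2\varepsilon_j$. Since $G_{xx}$ is the
maximum of $u_x^2$ over such $u$, Lemma \ref{basic}(b) applies. \hfill$\Box$

\medskip
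\textbf{Proof of Theorem \ref{scales}.}

\emph{1. The first level.} Let $j=j_0$. Statement $(B_j)$ is trivial. We have
$r_{j+3}\le N^C$, while $h_j$ and $1/\varepsilon_j$ are $N^{o(1)}$. We claim
that with probability at least $1-\exp(-N^{1/3})$ the following hold throughout
$Q(v,2r_{j+3})$. All entries satisfy $(M_0)_{ab}^2\le N^{-1/2}$. For every bond
and every node $x$ at either end of it, at least $2N/3$ of the nodes $z$ at the
other end have $w_{xz}\ge c/N$.

An entry of $M_0$ has the form $\langle o,Ao'\rangle$, where $\|A\|\le1$ and
$o,o'$ are different columns of Haar matrices. So the first claim follows from
concentration on the sphere. The block of a bond is $O'AO$ with independent
Haar matrices $O,O'$. Except with probability $e^{-cN}$ we have
$\|A\|_{\rm HS}^2\ge cN$, and a given column of $AO$ has norm at least $c$.
Multiplication by $O'$ makes its direction uniform. Two thirds of its squared
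coordinates then exceed $c/N$, with a smaller $c$, except with probability
$e^{-cN}$. Rows are treated in the same way. This proves the second claim.

Any two nodes at opposite ends of a bond are now joined by at least $2N^2/9$
walks of length three with conductances at least $c/N$. This gives (G2). Let
$\bar u_v$ be the mean of $u$ at $v$. Averaging over these walks gives
\[
\Gamma(u)\ge cN\sum_{\text{bonds }vv'}(\bar u_v-\bar u_{v'})^2
+c\sum_v\sum_{x\text{ at }v}(u_x-\bar u_v)^2 .
\]
The bonds form a Cayley graph of $\Z^D$, which is transient. Hence
$N\bar u_v^2\le C\Gamma(u)$, and
$\langle f,Gf\rangle\le C\|f\|_2^2+CN^{-1}\|f\|_1^2$. By \eqref{neumann},
$w_xG_{xx}\le1+CN^{-1/2}$. Since $m_x=0$, (G1) holds. This proves $(A_{j_0})$.

\emph{2. Defects are few.} Assume from now on $(A_j)$ and $(B_j)$. Let
$\Lambda$ be contained in a cube of radius $r_{J+3}$. By independence, the
probability that there are $\lceil h\rceil$ defects at mutual distances above
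$3r_{j+3}$ is at most $(|\Lambda|e^{-h_j})^h\le e^{-2h}$. Outside this event the
defects are covered by at most $h$ cubes of radius $3r_{j+3}$. Let $E$ be the
$2r_{J-1}$-neighbourhood of the defects. It is then admissible in
Lemma \ref{absorb} at scale $r_{J-1}$.

\emph{3. Proof of $(B_J)$.} Passing from $\Lambda\cap Q(a,2r_J)$ to $\Lambda$
adds only measurements at distance more than $r_J$ from $a$. By (M2) we may
therefore assume $\Lambda\subset Q(a,2r_J)$. By Lemma \ref{decay}, the
$j$-experiment gives range $r_{j+4}$ with mean error at most $e^{-r_j}$. Apply
Lemma \ref{absorb} for each $i\in I_j$ in turn, with $S$ the set of all
remaining nodes in $\Lambda$. Use the set $E$ at the last scale and the empty
set before it. Each of these fewer than $J$ steps multiplies the error bound by
at most $C|\Omega|^3$. So the expectation in $(B_J)$ is at most $e^{-2h}$ plus
a negligible term.

\emph{4. Thinning.} To prove $(A_J)$, take $\Lambda=Q(v,r_{J+3})$ and perform
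the $j$-experiment. Assume the conclusions of Step 2 and of Lemma \ref{glue},
and denote the form at this moment by $\Gamma_0$. Let $Z$ be the set of nodes
of $S_j^\Lambda$ within distance $2r_{j+3}$ of the defects. It has at most
$r_{j+4}$ indices. We carry out the rest of the $J$-experiment in a convenient
order, starting with the nodes of $U$. Along the way we discard at most $CJ$
events, each of probability at most $e^{-3h/2}$.

A \emph{stage at scale $r=r_i$} starts from the following situation:
\begin{itemize}
\item[(a)] $M$ has range $r$ with negligible error;
\item[(b)] every cube of radius $r$ contained in $\Lambda$ meets $U$;
\item[(c)] $U$ is $\lambda$-flat, with $1/r\le\lambda\le\varepsilon_j^{1/5}$.
\end{itemize}
It measures all of $U$ except the set $U'$ of its nodes that are isolated at
scale $r$. We claim that (a)--(c) then hold for $U'$, with $r^K$ and
$\lambda^\theta$ in place of $r$ and $\lambda$. They hold initially for
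$i=j+4$, by Lemma \ref{glue}, Step 2 and (G2).

The losses in \eqref{t1} and the changes of $m_x$ will add up to at most
$C\varepsilon_j^{1/25}$ over all stages and over Step 5. So we may assume
throughout that
\begin{equation}\label{keep}
|m_x|\le\frac12-\frac1{2j},\qquad
\Gamma(u)\ge\frac12\min_{\tilde u}\Gamma_0(\tilde u),\qquad
\|u\|_6^2\le2r_{j+2}\Gamma(u).
\end{equation}
Here $\tilde u$ ranges over the extensions of $u$ to the original set $U$.

Property (a) follows from Lemma \ref{absorb} and Markov's inequality. The error
bound starts at $e^{-r_j}$ and grows by a factor at most $e^{3h}$ per stage, so
it stays negligible by \eqref{order}.

For (b), a cube of radius $r^K$ contains $r^{K-30}$ cubes of radius $r$ at
mutual distances above $3r^{20}$. Choose a node of $U$ in each. These nodes are
isolated independently, each with probability at least $q/2$. So none of them
is isolated with probability at most $e^{-r}$, and a union bound applies.

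For (c), let $\Gamma(u)=1$ before the stage, and apply Lemma \ref{level} with
$\tau=\lambda^2$. The pieces have diameter at most $r^{16}$, so each contains
at most one node of $U'$. By Lemma \ref{basic}(a),
\[
\sum_{x\in U'}w_x(|u_x|-\lambda^2)_+^2\le1+C\lambda .
\]
For $f\ge0$ supported in $U'$, maximizing $\langle f,u\rangle^2$ therefore
gives
\[
\langle f,Gf\rangle\le(1+C\lambda)\sum_xf_x^2/w_x+2\lambda^3\|f\|_1^2 .
\]
Now apply Lemma \ref{thin}. By \eqref{t1},
$G'\le(1-\lambda^{1/5})^{-1}G$ on $U'$. By (a), the weights between nodes of
$U'$ are negligible before the stage, so \eqref{t2} gives
$\sum_{z\in U'}(w'_{xz})^2\le\lambda^\theta$. Thus $U'$ is
$\lambda^\theta$-flat, and the claim is proved.

\emph{5. Removal of the defects.} Perform the stages $i=j+4,\dots,J-3$. After
them the range is $r_{J-2}$, and
\[
\ln(1/\lambda)=\theta^{(\beta-1)j-6}j^2/5\ge50\ln r_{j+4}.
\]
So Lemma \ref{heal} applies to $Z$ with $\tau=1/r_{j+4}$. Its procedure
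measures at most $r_{j+5}$ nodes in all.

Consider a coordinate slab of width $r_{J-2}$. By (M2) and the maximal
inequality, the weight between its two sides stays negligible as long as no
node inside it is measured. We may assume this for all slabs at once. Two
points at distance at least $r_{J-1}$ are separated by more than $r_{j+5}$
disjoint slabs. Hence $M$ has range $r_{J-1}$ with negligible error throughout
the procedure. Since $e^{-7h}$ exceeds any negligible quantity, the selected
nodes lie within distance $r_{J-1}$ of $Z$, and so they lie in $E$. Thus we
have measured only nodes that the $J$-experiment measures.

Now perform the last stage, at scale $r_{J-1}$ and with $\lambda=\tau^{1/2}$,
keeping only the isolated nodes outside $E$. Property (b) is available for the
cubes that avoid $E$. At most $h$ of the separated cubes in Step 4 meet $E$, so
the same proof applies. We obtain (a)--(c) at scale $r_J$, with
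$\lambda\le r_{j+4}^{-1/2}$.

The nodes that remain to be measured lie within distance $2r_{j+3}$ of the
complement of $\Lambda$. By (M3), measuring them changes the rows in
$Q(v,r_{J+3}/2)$ negligibly. So \eqref{keep} and Lemma \ref{basic}(a) give (G1)
at level $J$. It suffices to check (G2) before these last measurements, with
twice the required conductances.

\emph{6. Connectivity.} Put $r=r_J$ and $R=r^K$. By (b), $U$ meets $Q(v,r)$.
For $x,z\in U$, join $v(x)$ to $v(z)$ by a shortest path in the grid
$3r_j\Z^D$. Then \eqref{poinc} and \eqref{keep} give
\begin{equation}\label{newp}
\sum_{x,z\in U,\ |x-z|\le18r}(u_x-u_z)^2\le r^{2D+5}\,\Gamma(u).
\end{equation}
Suppose that $U\cap Q(v,R)$ splits into two sets $A,A'$, both meeting
$Q(v,9r)$, with all conductances between them below $2R^{-3D}$. Put
$\varphi(x)=\exp(-|x-v|_1/\sqrt R)$ and
$|A|_\varphi=\sum_{x\in A}\varphi(x)^2$. We may assume
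$\frac12\le|A|_\varphi\le|A'|_\varphi$. Let $\partial$ be the sum of
$\varphi(x)^2$ over the pairs $x\in A$, $z\in A'$ with $|x-z|\le18r$. We claim
that
\begin{equation}\label{cheeger}
|A|_\varphi\le r^{D+2}\sqrt R\;\partial .
\end{equation}

On an interval of $3r\Z$ containing $0$, telescoping gives
\[
\sum_se^{-2|s|/\sqrt R}|f(s)-f(0)|
\le C\sqrt R\sum_se^{-2|s|/\sqrt R}|f(s+3r)-f(s)| .
\]
Take two independent points of $(v+3r\Z^D)\cap Q(v,R-r)$, with law proportional
to $\varphi^2$. Pass from one to the other a coordinate at a time, using this
inequality in each coordinate. It follows that for any bipartition of this
grid, the smaller mass is at most $C\sqrt R$ times the mass of the cut edges.

By (b), each point of this grid has a representative in $U$ within distance
$r$. Partition the grid according to whether the representative is in $A$ or in
$A'$. The cut edges have mass at most $C\partial$. Every node of $A\cup A'$ is
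within distance $5r$ of a representative, and each representative serves at
most $CNr^D$ nodes. The nodes that lie on the other side from their
representative have mass at most $C\partial$. This proves \eqref{cheeger}.

Now take $u=\varphi1_A$. By (a), pairs inside $A$ contribute at most
$Cr^2|A|_\varphi/R$ to $\Gamma(u)$. Pairs between $A$ and $A'$ contribute at
most $CN^2R^{-D}\le1/R$. Pairs leaving $Q(v,R)$ also contribute at most $1/R$,
because $\varphi\le e^{-\sqrt R/2}$ within distance $r$ of its boundary. So
\eqref{newp} and \eqref{cheeger} give
\[
|A|_\varphi\le Cr^{3D+9}R^{-1/2}|A|_\varphi .
\]
This is impossible, since $K>6D+18$. Hence (G2) holds. The discarded events
have total probability less than $e^{-h}$, which proves $(A_J)$. \hfill$\Box$

\section{The algebraic lower bound for the a posteriori entropy}

\textbf{Proof of Theorem \ref{main}(i).} Fix $N\ge N_0$ and let $T$ be large.
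Let $j$ be the largest level with $K^j\le\sqrt{\ln T}$. Then
\[
r_{j+4}\le\exp(K^4\sqrt{\ln T})=T^{o(1)},\qquad\ln T\le K^{2\beta j}.
\]
Let $\Lambda$ be a box with spatial side $\ell=T^{10}$ and times $|t|\le T^3$.
The bound on $\ln T$ shows that the volume conditions of Lemmas \ref{thin} and
\ref{glue} are satisfied.

Perform the $j$-experiment in $\Lambda$. By Theorem \ref{scales}, with
probability tending to one there are no defects and the conclusions of
Lemma \ref{glue} hold. In that case measure the nodes of $U$ with $0<t<T$, and
let $U'$ be the rest of $U$. With probability tending to one, \eqref{t1} holds.
By (M2) we may also assume that the rows with $|t|\ge T^3/3$ still have
negligible weight at distances $r_{j+1}$ and more.

Define $u$ on $U'$ as a function of time. Let it equal $0$ for $t\le0$ and $1$
for $T\le t\le T^3/3$. Let it then decrease linearly to $0$ at $t=2T^3/3$ and
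vanish afterwards. For any extension of $u$ to $U$, the function $\hat u$ rises
from $0$ to $1$ within $T$ steps along each of at least $c(\ell/r_j)^d$ columns
of the grid. So \eqref{t1} and \eqref{poinc} give
\begin{equation}\label{ohm}
\Gamma'(u)\ge\frac{\ell^d}{T\,r_{j+3}} .
\end{equation}

We now sort the pairs of indices that contribute to $\Gamma'(u)$. Those with an
index within distance $3r_{j+3}$ of the lateral boundary of $\Lambda$
contribute at most $CNr_{j+3}\ell^{d-1}T^3$, because the rows have norm one.
Among the others, those with an index in $|t|\ge T^3/3$ contribute at most
$CN\ell^dr_{j+1}^2T^{-3}$. Both bounds are $o(\ell^d/T^2)$. Each remaining pair
joins the set $A$ of indices in $\Lambda\cap\{t\le0\}$ to the set $B$ of
indices in $\Lambda\cap\{t\ge T\}$. Hence \eqref{ohm} implies
\begin{equation}\label{cross}
\E\,w(A,B)\ge\frac{\ell^d}{T\,r_{j+4}} .
\end{equation}

It remains to return to the physical experiment. Measure all remaining nodes of
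$\Lambda$ with $0<t<T$. By (M1), \eqref{cross} persists. The same state can be
reached in another order: first measure all nodes of $\Lambda$ with $0<t<T$,
and then carry out the measurements of the $j$-experiment in $A$ and in $B$. By
(M2), the second step does not increase $\E\,w(A,B)$. So \eqref{cross} holds
when exactly the nodes of $\Lambda$ with $0<t<T$ are measured.

This experiment has the same law on a torus of side $L\ge T^{11}$. By (M1),
\eqref{cross} still holds after all nodes of the torus with $0<t<T$ are
measured. Sum over $\lfloor L/\ell\rfloor^d$ disjoint spatial translates of
$\Lambda$ and apply Lemma \ref{static}. We obtain
\[
s_L(T)\ge\frac cT\exp(-K^4\sqrt{\ln T}),
\]
which proves the theorem. \hfill$\Box$

\medskip
\textbf{Remark.} The proof of (i) uses the observation only through
\eqref{instr} and a positive lower bound on $\int(1-\mu^2)\,d\nu$. So it
applies to every instrument of this form that is not purely projective. The
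assumption $d\ge2$ enters only through transience at the first level and
through the Sobolev inequality in Lemma \ref{glue}.

\section{Conclusion}

For quasi-free Fermi fields in two or more dimensions, a complete continual
observation need not produce an exponential collapse in infinite volume. At a
bounded observation rate and with sufficiently many components, the posterior
correlations conduct through space-time at all scales. The entropy density then
obeys the lower bound of Ohm's law up to a factor $T^{o(1)}$. Frequent counting
disconnects the same network and restores the exponential law.

Several predictions remain unproved here. We have not removed the factor
$T^{o(1)}$, proved a matching upper bound, or shown that there is a single
critical rate. The exponential phase is obtained only for the counting
observation. Small $N$, number conserving kicks, and the logarithmic correction
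to the area law predicted in \cite{PGM,CB} are not treated.

\end{document}
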